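\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\def\sQ{{\mathsf Q}}
\def\se{{\mathsf e}}
\def\ii{{\mathbf i}}
\def\ov{\overline}
\def\wh{\widehat}
\def\p{\partial}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\eu}{eu}

\begin{document}
\title[Stokes matrices for root stacks and weighted blowups]
{Stokes Matrices for the Quantum Cohomologies of Root Stacks and Weighted Blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
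We prove that Dubrovin's conjecture, in the refined form known as Gamma conjecture II, passes from a smooth projective Deligne--Mumford stack and a smooth centre to every weighted blowup along that centre. In particular it holds for a root stack along a simple normal crossing divisor whenever it holds for the strata. No positivity is assumed, and convergence of the quantum cohomology of the new stack is part of the conclusion. The proof uses a bilinear identity on a master space, Mellin--Barnes integrals and a Riemann--Hilbert problem.
\end{abstract}
\maketitle

\section{Introduction}

The genus zero Gromov--Witten invariants of an orbifold $X$ define a Frobenius manifold. Its first structure connection has an irregular singular point, which gives a Stokes matrix when the quantum product is semi-simple. Dubrovin \cite{D} conjectured that this is the Euler matrix of a full exceptional collection in $D^b(X):=D^b{\rm coh}(X)$. The refinement of \cite{GGI,CDG} also prescribes the flat sections from which the matrix is computed. We use it in the following form; the notation is recalled in Section~2.

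\begin{defn}\label{def:gamma}
An orbifold $X$ \emph{satisfies Gamma conjecture II} if its big quantum cohomology converges and is generically semi-simple, and if an asymptotic basis of flat sections has the form $(\cZ(\cE_1),\dots,\cZ(\cE_N))$ for a full exceptional collection $(\cE_1,\dots,\cE_N)$ in $D^b(X)$. It satisfies the \emph{lattice form} of the conjecture if the same holds with the $\cE_i$ only required to be classes in $K_0(X)$.
\end{defn}

The Stokes matrix is then $(\chi(\cE_i,\cE_j))$, and the central connection matrix is given by the Gamma class and the Chern characters of the $\cE_i$.

Iwaki and Takahashi \cite{IT} proved the statement on Stokes matrices for the orbifold lines $\PP^1_{(a_1,a_2,a_3)}$ with $\sum 1/a_i>1$, using homological mirror symmetry. The Gamma integral structure of these lines was studied in \cite{MST}, and Ke \cite{Ke} proved semi-simplicity for all orbifold lines. Gamma conjecture II is known for projective spaces and Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK}, del Pezzo surfaces \cite{HKLSu} and Milnor hypersurfaces \cite{HKLSo}.

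An orbifold line is a root stack of $\PP^1$ along finitely many points. We show that the root construction preserves the conjecture in every dimension.

\begin{thm}\label{thm:root}
Let $\Delta_1,\dots,\Delta_n$ be smooth divisors with normal crossings in an orbifold $X$. Suppose that $X$ and all non-empty intersections $\bigcap_{i\in I}\Delta_i$ satisfy Gamma conjecture II. Then for all positive integers $a_1,\dots,a_n$ so does the stack obtained by taking an $a_i$-th root of each $\Delta_i$. In particular its Stokes matrix is the Euler matrix of a full exceptional collection.
\end{thm}

For $X=\PP^1$ this contains the theorem of \cite{IT}, with no condition on the number or the orders of the points. By the results just quoted it also applies, with arbitrary orders, to
\begin{itemize}
\item $\PP^n$ with a quadric and any number of hyperplanes;
\item a quadric with any number of hyperplane sections;
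\item $\PP^3$ with a cubic, $\PP^4$ with two quadrics, and $\PP^n\times\PP^m$ with a divisor of bidegree $(1,1)$.
\end{itemize}

A root of a smooth divisor is a weighted blowup in codimension one. Theorem~\ref{thm:root} follows from our main theorem, which treats all weighted blowups.

\begin{thm}\label{thm:main}
Let $Y$ be a weighted blowup of an orbifold $X$ along a smooth centre $Z$. Suppose that the quantum cohomologies of $X$ and $Z$ converge.
\begin{enumerate}
\item The quantum cohomology of $Y$ converges. It is generically semi-simple if and only if those of $X$ and $Z$ are.
\item $Y$ satisfies the lattice form of Gamma conjecture II if and only if $X$ and $Z$ do.
\item If $X$ and $Z$ satisfy Gamma conjecture II, then so does $Y$.
\end{enumerate}
\end{thm}

Behind this is Theorem~\ref{thm:analytic}, which does not need semi-simplicity. It says that the Orlov decomposition of $D^b(Y)$ splits the first structure connection of $Y$ on sectors. We do not prove a converse of (3) at the level of objects.

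The closest earlier work is Iritani's. He proved an analytic decomposition for toric weighted blowups under a weak Fano hypothesis \cite{I3}, and a formal decomposition for ordinary blowups of varieties \cite{I5}; see \cite{GYY} for flips. In \cite{I4} he proposed recovering the quantum cohomology of a blowup from Orlov's decomposition by a Riemann--Hilbert problem. The Gamma structure was compared with Orlov's decomposition for point blowups in \cite{MX}, and for the extremal quantum cohomology of standard flips, by Mellin--Barnes integrals, in \cite{SS}. For root stacks along nef divisors there is a mirror theorem \cite{TY}.

The proof has three steps. In Section~3 we establish the formal decomposition in the generality we need. The master space and its Fourier transforms come from \cite{I5,IK}. We replace the finite generation argument of \cite{I5} by a bilinear identity, in the spirit of the wall-crossing formula of \cite{GW}. In Section~4 we identify the decomposition with Orlov's in the limit where only curves contracted in $X$ are counted. In Section~5 we deform away from this limit, following the proposal of \cite{I4}.

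\section{Preliminary}

\subsection{First structure connection}
An \emph{orbifold} is a smooth proper Deligne--Mumford stack over $\CC$ which is a quotient stack and has a projective coarse space. It may be disconnected or have generic stabilizers. The components $F_v$ of the inertia stack $IF$ of an orbifold $F$ are its \emph{sectors}. Put $H(F)=H^{\rm even}(IF,\CC)$ and $(\alpha,\beta)=\int_{IF}\alpha\,{\rm inv}^*\beta$. Let $\deg_0$ be half the cohomological degree, $\deg=\deg_0+{\rm age}$, and $\mu=\deg-\frac12\dim F$. We write $\ii=\sqrt{-1}$. A bar denotes the substitution $z\mapsto-z$, and $\equiv$ between rational numbers means congruence modulo $\ZZ$.

Let $\star=\star_\tau$ be the big quantum product \cite{AGV}, with Novikov variables $\sQ^d$. For dual bases $\{\phi_i\},\{\phi^i\}$ put
\[
M\alpha=\alpha+\sum_{d,n,i}\frac{\sQ^d}{n!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\phi^i}{z-\psi}\Big\rangle_{0,n+2,d}\phi_i,\qquad L=M^{-1}.
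\]
We use the standard identities (see \cite[\S2]{I1})
\begin{gather}
z\p_\alpha M=M\circ(\alpha\star),\qquad(\ov{M\alpha},M\beta)=(\alpha,\beta),\qquad M1=1+\tau/z+O(z^{-2}),\label{eq:M}\\
M(\tau+t+\rho;\sQ^d)=e^{(t+\rho)/z}M(\tau;\sQ^de^{\rho\cdot d}),\qquad t\in\CC,\ \rho\in H^2(F).\label{eq:div}
\end{gather}
If $\sQ=0$ and $\tau$ is untwisted, then $M=e^{\tau/z}$ and $\star$ is the Chen--Ruan product.

Set $\sQ=1$. The product is a series in the exponentials of the coordinates on $H^2(F)$ and in the other coordinates. Let $U_F\subset H(F)$ be the interior of its set of absolute convergence. This set is connected, and we say that the quantum cohomology \emph{converges} if it is non-empty. With $E$ the Euler vector field, the first structure connection on $U_F\times\CC^*$ is
\[
\nabla_\alpha=\p_\alpha+z^{-1}\alpha\star,\qquad\nabla_{z\p_z}=z\p_z-z^{-1}E\star+\mu .
\]
It has the fundamental solution $Lz^{-\mu}z^{c_1(F)}$.

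\begin{lem}\label{lem:conv}
Let $\omega$ be a line bundle on the coarse space of $F$ and let $\tau^0\in H(F)$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\omega$ is ample and $\tau^0$ is untwisted.
\item[(b)] $\omega$ is nef, $c_1(F)+C\omega$ is ample for some $C$, and $\tau^0$ is a sum of classes of degree $<1$.
\end{enumerate}
With $\sQ^d=Q^{\omega\cdot d}$, the product is a well-defined power series in $Q$ and $\tau-\tau^0$. It converges near the origin if and only if $U_F\ne\emptyset$. In that case $\tau+\omega\log Q\in U_F$ for $(Q,\tau)$ near $(0,\tau^0)$ with $Q\ne0$.
\end{lem}
\begin{proof}
The coordinates on $H^0(F)$ do not occur. Call a coordinate large if its class has degree $>1$ in case (a), or $<1$ in case (b). Consider a monomial of order $n$ in $Q$ and the coordinates that are neither large nor on $H^2(F)$. By the dimension axiom its coefficient is a polynomial of degree $O(n+1)$ in the large coordinates and the $e^{\pm t}$, where $t$ runs over integral coordinates on $H^2(F)$. For such polynomials, the supremum on a fixed polydisc and the sum of the absolute values of the coefficients agree up to a factor $C^{n+1}$. All assertions follow.
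\end{proof}

\subsection{Gamma class and Stokes matrix}
Following \cite{I1}, for $\xi\in H(F)$ put
\[
\cZ(\xi)=(2\pi)^{-\dim F/2}Lz^{-\mu}z^{c_1(F)}\,\wh\Gamma_F\,(2\pi\ii)^{\deg_0}{\rm inv}^*\xi .
\]
Here $\wh\Gamma_F=\prod\Gamma(1-f+\delta)$, over the Chern roots $\delta$ of $TF$ on each sector with their ages $f\in[0,1)$. We write $\cZ(\cE)$ when $\xi$ is the orbifold Chern character $\sum e^{2\pi\ii f+\delta}$ of $\cE$. The pairing $[y,y')=(y(e^{-\pi\ii}z),y'(z))$ of flat sections satisfies
\begin{equation}\label{eq:chi}
[\cZ(\cE),\cZ(\cE'))=\chi(\cE,\cE').
\end{equation}
Put $\gamma(x)=z^x\Gamma(x)$. For a bundle $N$ put $\gamma(N)=\prod\gamma(f+\delta/z)$, where now the ages are taken in $(0,1]$. The definitions give
\begin{equation}\label{eq:period}
\{\alpha,\xi\}_F:=(\alpha,M\cZ(\xi))=(2\pi z)^{-\dim F/2}\int_{IF}\alpha\,\gamma(TF)\,(2\pi\ii/z)^{\deg_0}\xi .
\end{equation}

Suppose that $E\star_\tau$ has simple eigenvalues, as it does generically in the semi-simple case. A flat section $y$ has \emph{type} $(u,\phi)$ if $e^{u/z}y$ tends to a vector of square $1$ as $z\to0$ in a sector $|\arg z-\phi|<\frac\pi2+\varepsilon$. By the differential equation, that vector is an eigenvector with eigenvalue $u$. If the ray $u+e^{\ii\phi}\RR_{>0}$ contains no eigenvalue, such a section exists and is unique up to sign.

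A phase $\phi$ is \emph{admissible} if the numbers ${\rm Im}(e^{-\ii\phi}u)$ are distinct. The sections of type $(u,\phi)$, in decreasing order of these numbers, then form an \emph{asymptotic basis}. Its Gram matrix for $[\ ,\ )$ is the Stokes matrix \cite[\S\S2.5--2.6]{GGI}. Changing $(\tau,\phi)$ changes the basis by signs and by mutations $(y,y')\mapsto(y'-[y,y')y,\,y)$ and their inverses. By \eqref{eq:chi}, Definition~\ref{def:gamma} does not depend on $(\tau,\phi)$.

\begin{lem}\label{lem:rays}
Let $y_i$ have type $(u_i,\phi_i)$, where the $u_i$ are the $N$ simple eigenvalues and $\phi_1\ge\dots\ge\phi_N>\phi_1-2\pi$. Suppose that the rays $u_i+e^{\ii\phi_i}\RR_{\ge0}$ are disjoint, and that rays with the same phase $\phi$ are ordered by decreasing ${\rm Im}(e^{-\ii\phi}u_i)$. Then a sequence of mutations takes $(y_1,\dots,y_N)$ to an asymptotic basis.
\end{lem}

This is the criterion of \cite[Theorem 3.8]{HK}; see also \cite[\S3]{HKLSo} and \cite[\S\S2.6, 5]{GGI}. It is stated there for Fano manifolds, but it concerns only the semi-simple Frobenius manifold. The $y_i$ are Laplace integrals along the rays, which form a distinguished system of paths, and the braid moves to a parallel system act by mutations.

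\subsection{Weighted blowups}
Let $Z\subset X$ be smooth of codimension $m$. A \emph{weighted centre} with positive integer weights $w_1,\dots,w_m$ is a filtration $(I_n)_{n\in\ZZ}$ of $\cO_X$ of the following local form. \'Etale locally there are coordinates $x_1,\dots,x_m$ defining $Z$ such that $I_n$ is generated by the monomials of weight at least $n$. The stack
\[
W^\circ={\rm Spec}_X\bigoplus_{n\in\ZZ}I_nt^{-n}
\]
is smooth, with $t$ and $\tilde x_i=x_it^{-w_i}$ replacing the $x_i$ as coordinates. Let $\CC^*$ act with weights $-1$ on $t$ and $w_i$ on $\tilde x_i$. The \emph{weighted blowup} is
\[
\pi:Y=[(W^\circ\setminus\{\tilde x=0\})/\CC^*]\longrightarrow X .
\]
Let $\iota:D=\{t=0\}\to Y$ be the exceptional divisor and $q:D\to Z$ the projection. Put $r=\sum w_i$. We assume $r\ge2$, since otherwise $Y=X$. For $m=1$, $Y$ is the $r$-th root stack along $Z$. The class $c_1(Y)=\pi^*c_1(X)-(r-1)D$ is $\pi$-ample.

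Put $V_0=X$ and $\Phi_0=\pi^*$. For $1\le j<r$ put $V_j=Z$ and $\Phi_j=\cO(jD)\otimes\iota_*q^*$. The next statement is proved by Orlov's argument \cite{O}.

\begin{prop}\label{prop:sod}
The $\Phi_j$ are fully faithful, and
\[
D^b(Y)=\langle\Phi_{r-1}D^b(Z),\dots,\Phi_1D^b(Z),\Phi_0D^b(X)\rangle .
\]
\end{prop}
\begin{proof}
In local coordinates one finds $R\pi_*\cO_Y=\cO_X$, $Rq_*\cO_D=\cO_Z$, and $Rq_*\cO_D(kD)=0$ for $0<k<r$. Together with the triangle $\cE(-D)[1]\to\iota^*\iota_*\cE\to\cE$, this gives full faithfulness and semi-orthogonality. The functors have right adjoints. If $\cE$ is right orthogonal to their images, then $R\pi_*\cE(-kD)=0$ for $0\le k<r$. The Koszul complex of the $\tilde x_i$ extends this to all $k$. Hence $\cE=0$, since $W^\circ\setminus\{\tilde x=0\}$ is quasi-affine over $X$.
\end{proof}

On a sector $Z_v$, let $N_i$ be the formal line summands of the graded normal bundle, with weights $w_i$, Chern roots $\rho_i$ and ages $f_i\in[0,1)$. The sectors of $D$ over $Z_v$ are the weighted projective bundles $D_{v,k}$, $k\in\QQ/\ZZ$, spanned by the directions with $w_ik\equiv f_i$. The age of $\cO(D)$ on $D_{v,k}$ is $k$ modulo $\ZZ$. Integration along the fibres is given by
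\begin{equation}\label{eq:push}
q_*\varphi(D)=-\Res_{x=0}\frac{\varphi(x)\,dx}{\prod_{w_ik\equiv f_i}(\rho_i-w_ix)} .
\end{equation}
Here and below, functions are first expanded in nilpotent classes.

The fibres of $ID\to IZ$ have total Betti number $r$, and $IY\setminus ID=IX\setminus IZ$. Additivity of virtual Poincar\'e polynomials gives
\begin{equation}\label{eq:rank}
\dim H(Y)=\dim H(X)+(r-1)\dim H(Z).
\end{equation}
By Grothendieck--Riemann--Roch, the $\Phi_j$ act on Chern characters by the maps $\Phi_0\xi=\pi^*\xi$ and
\begin{equation}\label{eq:grr}
\Phi_j\xi=\sum_v\sum_{0\le k<1}\iota_{v,k*}\Big(q^*\xi\cdot\frac{e^{j(D+2\pi\ii k)}-e^{(j-1)(D+2\pi\ii k)}}{D^{\delta_{k,0}}}\Big),
\end{equation}
where $\iota_{v,k}:D_{v,k}\to IY$ is the inclusion. We use these formulas for all $\xi\in H(V_j)$.

\section{Formal Decomposition}

\subsection{The master space}
Define
\[
W=\big[\{(\,\cdot\,,t_0,t_\infty)\in W^\circ\times\CC^2:(\tilde x,t_0)\ne0,\ (tt_0,t_\infty)\ne0\}/(\CC^*)^2\big],
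\]
where the two factors act on $(\tilde x_i,t,t_0,t_\infty)$ with weights $(w_i,-1,1,0)$ and $(0,0,1,1)$. This is a weighted blowup of $X\times\PP^1$, with exceptional divisor $\wh D=\{t=0\}$. Let $p:W\to X$ be the projection.

Let $T=\CC^*$ scale $t_0$, with equivariant parameter $\lambda$. The fixed loci and the equivariant Chern roots of their normal bundles are
\[
Y=\{t_0=0\}:\ \lambda-D,\qquad Z=\{t=\tilde x=0\}:\ \lambda,\ \rho_i-w_i\lambda,\qquad X=\{t_\infty=0\}:\ -\lambda .
\]

We record a curve class $d$ by $\sQ^d=\sQ^{p_*d}Q_Y^{Y\cdot d}Q_X^{X\cdot d}$. Its degree is $c_1(W)\cdot d$, so that $\deg Q_Y=r$ and $\deg Q_X=2-r$. Let $\deg z=\deg\lambda=1$. Introduce a variable $S$ of degree $1-r$, and put
\[
S_Y=Q_YS,\qquad S_Z=S,\qquad S_X=Q_X^{-1}S .
\]
Fix a sufficiently divisible integer $\se$. The divisor $X+Y$ is $p$-ample. Fix an ample line bundle $\omega$ on the coarse space of $X$ such that the equivariant class $\wh\omega=p^*\omega+[X]+[Y]$ is ample. We also write $\omega$ for its pull-backs.

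Let $M_W$ be the equivariant version of $M$. Its parameter $\theta$ ranges over a finite-dimensional graded subspace of $H_T(W):=H_T^{\rm even}(IW)$ that generates it over $\CC[\lambda]$. The coordinates are graded so that $\deg\theta=1$. For homogeneous $\alpha$, virtual localization \cite{GP,Liu} shows that the coefficients of $M_W\alpha|_F$ on a fixed locus $F$ are homogeneous rational functions of $\lambda$ and $z$. We expand them at $\lambda=\infty$, which is the same as expanding at $z=0$.

\subsection{Fourier transforms}
Let $F$ be one of $Y,Z,X$. In this subsection and the next, write its normal roots on a sector as $\nu_i=n_i\lambda+\delta_i$, with ages $a_i\in[0,1)$. Put $c=\sum n_i$, which equals $1$, $1-r$, $-1$ in the three cases, and put $\eu=\prod_{a_i=0}\nu_i$. Choose logarithms of the $n_i$ and define
\[
G=\prod_ig_{a_i}(\nu_i),\qquad g_a(\nu)=\nu^{a-\frac12}\exp\Big(\frac{\nu-\nu\log\nu}z-\sum_{n\ge2}\frac{B_n(a)}{n(n-1)}\Big(\frac z\nu\Big)^{n-1}\Big).
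\]
The series $\ov{g_a}(\nu)$ is the Stirling expansion of $(2\pi z)^{-1/2}\gamma(a+\nu/z)$. Hence $g_a(\nu-z)=(\nu-az)g_a(\nu)$. The symmetry of the Bernoulli polynomials gives $G\cdot{\rm inv}^*\ov G=1/\eu$. For $f\in H(F)[z^{\pm1}]((\lambda^{-1}))$ put
\[
(\cS f)(\lambda)=G(\lambda)^{-1}G(\lambda-z)f(\lambda-z).
\]

Let $\cF f$ be the formal stationary phase expansion of $(2\pi z)^{-1/2}\int S_F^{\lambda/z}Gf\,d\lambda$ at a critical point $\lambda_*$. Explicitly, $\log S_F=\sum n_i\log(n_i\lambda_*)$ and
\begin{equation}\label{eq:F}
\cF f=\sqrt{\lambda_*/c}\;\Big[\exp\Big(\frac{z\p_\eta^2}{2c\lambda_*}\Big)\,e^{\eta+c\lambda_*\eta^2/2z}\big(S_F^{\lambda/z}Gf\big)\big|_{\lambda=\lambda_*e^\eta}\Big]_{\eta=0}.
\end{equation}
Differentiation under the integral and translation of $\lambda$ give
\begin{equation}\label{eq:rules}
\cF(\lambda f)=zS_F\p_{S_F}\cF f,\qquad\cF(\cS f)=S_F\cF f .
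\end{equation}
If $f=f_n\lambda^n+O(\lambda^{n-1})$, then
\begin{equation}\label{eq:lead}
\cF f=e^{c\lambda_*/z}\sqrt{\lambda_*/c}\,\prod_i(n_i\lambda_*)^{a_i-\frac12-\delta_i/z}\,\big(f_n\lambda_*^n+O(\lambda_*^{n-1})\big).
\end{equation}

\begin{prop}\label{prop:cone}
There is $\sigma'\in H(F)[\lambda_*^{\pm1/\se}][[\sQ,\theta]]$, homogeneous of degree one, such that for $\sigma=c\lambda_*-\sum\delta_i\log(n_i\lambda_*)+\sigma'$ and all $\alpha\in H_T(W)$,
\[
K_F\alpha:=L_F(\sigma)\,\cF(M_W\alpha|_F)\in H(F)[z]((\lambda_*^{-1/\se}))[[\sQ,\theta]].
\]
At $\sQ=\theta=0$ the class $\sigma'$ is untwisted and is $O(\lambda_*^{-1})$.
\end{prop}
\begin{proof}
We use Givental's cone with the sign of $z$ reversed. It is the union of the spaces $zM(\tau)H[[z]]$, and its tangent space along such a space is $M(\tau)H[[z]]$. The same holds for twisted theories \cite[Appendix B]{CCIT1}.

Localize $zM_W1|_F$, and group the fixed loci by the maximal connected subcurve in $F$ that carries the last marking. The branches leaving this subcurve act as descendant insertions. So $zM_W1|_F$ lies on the cone of $F$ twisted by the inverse Euler class of its normal bundle, as in \cite{Br,CCIT2}. Tseng's quantum Riemann--Roch theorem \cite{T} says that multiplication by $G$ takes this cone to the untwisted one. Differentiating in $\theta$, we get
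\[
G\,M_W\alpha|_F=M_F(\varsigma)\,v,\qquad v\in H(F)[z]((\lambda^{-1/\se}))[[\sQ,\theta]],
\]
where $\varsigma=\sum(\nu_i-\nu_i\log\nu_i)+O(\sQ,\theta)$ does not depend on $\alpha$.

Insert this into \eqref{eq:F} and absorb the scalar exponentials in $1/z$ into $\varsigma$. Use \eqref{eq:div} to remove the constant $c\lambda_*-\sum\delta_i\log(n_i\lambda_*)$. At $\sQ=\theta=0$ the remaining parameter is $O(\lambda_*\eta^3)+O(\eta)+O(\lambda_*^{-1})$. With $\eta=\lambda_*^{-1/3}x$ it is a power series in $x$ and $\lambda_*^{-1/3}$ without constant term. The operator in \eqref{eq:F} becomes $\exp(hz\p_x^2/2)$ with $h=\lambda_*^{-1/3}/c$.

Treat $h$ as a formal variable, and solve
\[
\p_h\varsigma=\tfrac12\,\p_x\varsigma\star_\varsigma\p_x\varsigma,\qquad
\p_hv=\tfrac z2\,\p_x^2v+A\,\p_xv+\tfrac12(\p_xA)v,\qquad A=\p_x\varsigma\,\star_\varsigma,
\]
with the given initial values. By \eqref{eq:M}, $M_F(\varsigma)v$ then solves the heat equation $\p_h=z\p_x^2/2$. This is a form of the argument of \cite[\S8]{CG}. No negative powers of $z$ appear in $v$. For each monomial in $\sQ,\theta$, the powers of $\lambda_*$ are bounded above independently of the order in $h$ and $x$. We may therefore put $x=0$ and $h=\lambda_*^{-1/3}/c$.

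Homogeneity makes the coefficients of $\sigma'$ Laurent polynomials. At $\sQ=\theta=0$ the flow of $\varsigma$ stays in the untwisted cohomology ring, which gives the last claim.
\end{proof}

\subsection{A bilinear identity}
Let $\Res$ denote the coefficient of $\lambda^{-1}$.

\begin{lem}\label{lem:planch}
Summing over the $|c|$ critical points, we have
\[
\sum_{\lambda_*}(\ov{\cF f},\cF g)={\rm sgn}(c)\sum_{k\in\ZZ}S_F^{-k}\Res\,(\ov f,\cS^kg/\eu).
\]
\end{lem}
\begin{proof}
Take $f$ and $g$ on mutually inverse sectors, and put $B(f,g)=\sum_{\lambda_*}\ov{\cF f}\,\cF g$, before integration. By \eqref{eq:lead} the exponentials, logarithms and fractional powers cancel. So each summand is the same Laurent series in $\lambda_*^{-1}$, and the sum is a series in $S_F$.

Let $B_0$ be its constant term. It is continuous for the $\lambda^{-1}$-adic topology. By \eqref{eq:rules}, $B_0(\lambda f,g)=B_0(f,\lambda g)$. Hence $B_0(f,g)=\ell(\ov fg/\eu)$ for a continuous functional $\ell$ that is linear over $H^{\rm even}(F_v)[z^{\pm1}]$.

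Also $B_0(\cS^{-1}f,\cS g)=B_0(f,g)$, which says that $\ell$ is invariant under $\lambda\mapsto\lambda-z$. Every series of residue zero has the form $\varphi(\lambda)-\varphi(\lambda-z)$, so $\ell$ is a multiple of $\Res$. By \eqref{eq:lead}, $\ell(\lambda^{-1})=|c|/c$. Finally, the coefficient of $S_F^{-k}$ in $B(f,g)$ is $B_0(f,\cS^kg)$.
\end{proof}

\begin{prop}\label{prop:bilinear}
For $\alpha,\beta\in H_T(W)$,
\[
(\ov{K_Y\alpha},K_Y\beta)=(\ov{K_X\alpha},K_X\beta)+\sum_{\lambda_*}(\ov{K_Z\alpha},K_Z\beta).
\]
\end{prop}
\begin{proof}
By Lemma~\ref{lem:planch} and \eqref{eq:M}, it suffices to show for every $k\in\ZZ$ that the coefficients of
\begin{equation}\label{eq:poly}
\sum_F(S/S_F)^k\,\big(\ov{M_W\alpha|_F},\ \cS^k(M_W\beta|_F)/\eu\big)
\end{equation}
are polynomial in $\lambda$. We use the construction of shift operators \cite{BMO,I2}.

Let $W_k\to\PP^1$ be the $W$-bundle associated with the $k$-th power of the action. The torus $T\times\CC^*$ acts with weight $z$ on $T_0\PP^1$. It acts on the fibres over $\infty$ and $0$ through the characters $\lambda$ and $\lambda-kz$. Equivariant classes on $IW$ extend canonically to $IW_k$. Consider the generating series of the equivariant invariants of $W_k$ of degree one over $\PP^1$, with $\alpha$ inserted on the fibre over $\infty$, $\beta$ on the fibre over $0$, and any number of insertions $\theta$. Its coefficients are polynomials, since $W_k$ is proper.

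A fixed map consists of a horizontal component, given by a point of a sector $F_v$, and of fixed maps into the two fibres. For $k=0$ this is the usual graph space, and localization gives \eqref{eq:poly}; see \cite{CCK} for orbifolds. For general $k$ the fixed loci are the same, and three things change.
\begin{itemize}
\item Over $0$, $\lambda$ is replaced by $\lambda-kz$.
\item The class of the horizontal component contributes $Q_Y^{-k}$, $1$, $Q_X^k$ for $F=Y,Z,X$. This is $(S/S_F)^k$.
\item The root $\nu_i$ gives a line bundle of degree $-n_ik$ on the horizontal component. Its cohomology contributes
\[
\prod_{b<0}(\nu_i+bz)\Big/\prod_{b\le-n_ik}(\nu_i+bz),\qquad b\equiv-a_i .
\]
\end{itemize}
The product of the last factors is $G(\lambda-kz)/(G(\lambda)\eu)$. So the series is \eqref{eq:poly}.
\end{proof}

\subsection{Leading terms at the two divisors}
Let $F$ be $X$ or $Y$, with normal root $\nu$ and age $a$. Put $s=S_Y$ for $F=Y$, and $s=S_X^{-1}$ for $F=X$. For $F=Y$ we now multiply $\cF$ by $s^{-D/z}$. In both cases we then have $\cF(\nu f)=zs\p_s\cF f$ and
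\begin{equation}\label{eq:Fdiv}
\cF(M_W\alpha|_F)=M_F(s+\sigma';\,\sQ^ds^{-F\cdot d})\,K_F\alpha .
\end{equation}
By \eqref{eq:rules} and \eqref{eq:lead}, $\cF1=s^ae^{s/z}$ for the right choice of sign. Applying \eqref{eq:rules} again, for a polynomial $\varphi$ and $k\in-a+\ZZ_{\ge0}$,
\begin{equation}\label{eq:discrete}
\cF\Big(\frac{\varphi(\nu)}{\prod_{0<b\le k,\,b\equiv k}(\nu+bz)}\Big)=\sum_{n\ge0}\varphi((n-k)z)\frac{s^{n-k}}{n!\,z^n}.
\end{equation}

Put $\zeta=(Q_F/s)^{1/\se}$. Its degree is positive for $Y$ and negative for $X$. Let $\mathsf M$ be the monoid generated by $\zeta^{\pm1}$, $s^{1/\se}$, $Q_X^{1/\se}$, $Q_Y^{1/\se}$, the coordinates of $\theta$, and the $\sQ^d$ with $d$ effective. Let $\kappa_F\alpha$ be the restriction of $\alpha$ to the sectors of $F$ with $a=0$, evaluated at $\nu=0$. Write $\alpha_v(\lambda)=\alpha|_{Z_v}$, and let $\iota_v:Z_v\to IX$ be the inclusion.

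\begin{lem}\label{lem:edge}
The series $\cF(M_W\alpha|_F)$, $\sigma'$ and $K_F\alpha$ involve only monomials in $\mathsf M$. The part of the first that involves only $\zeta$, evaluated at $\zeta=1$, is
\begin{align*}
I_Y\alpha&=\kappa_Y\alpha+\sum_{v}\sum_{k\in\QQ_{>0}}\iota_{v,k*}
\frac{\alpha_v(D-kz)\prod_{0<b<k,\ b\equiv k}(D-bz)}{\prod_i\prod_{0<b\le w_ik-f_i,\ b\equiv w_ik-f_i}(\rho_i-w_iD+bz)},\\
I_X\alpha&=\kappa_X\alpha+\sum_v\sum_{k\in\ZZ_{>0}}\iota_{v*}\frac{\alpha_v(kz)\prod_i\prod_{0<b<w_ik,\ b\equiv f_i}(\rho_i-bz)}{k!\,z^k}.
\end{align*}
\end{lem}
\begin{proof}
Let $f$ be the coefficient of $\sQ^d$ times a monomial in $\theta$ in $M_W\alpha|_F$, on one sector. Fixed loci whose last marking is on a component mapping into $F$ contribute Laurent polynomials in $\lambda$ and $z$.

Otherwise the marking lies on a cover of an orbit closure, which meets $F$ with some order $k>0$, $k\equiv-a$. This cover has class $Q_F^k$ or $(Q_XQ_Y)^k$. The leading coefficient of the map at the marking shows that $\psi=-\nu/k$. So the contribution has the denominator $\nu+kz$, to the first power. There is no pole at $\lambda=0$, because the expansion of $f$ in $z^{-1}$ has polynomial coefficients. Thus $f$ has the form occurring in \eqref{eq:discrete}, with $\varphi$ a polynomial over $H(F)[z^{\pm1}]$.

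This proves the claim on monomials for $\cF(M_W\alpha|_F)$. It also shows that, apart from $\kappa_F\alpha$, a pure power $Q_F^ks^{-k}$ comes only from maps that consist of a single cover from $F$ to $Z$, with $\alpha$ inserted at the end in $Z$. By \eqref{eq:discrete}, its coefficient is
\begin{equation}\label{eq:res}
\prod_{0<b<k,\ b\equiv k}(b-k)z\ \cdot\ \big[(\nu+kz)f\big]_{\nu=-kz}.
\end{equation}

These covers lie in $\wh D$ for $F=Y$, and in $\{\tilde x=0\}\cong Z\times\PP^1$ for $F=X$. Such a cover is determined by its end point in $IF$ and its leading coefficient there. Rescaling the domain acts on that coefficient with weight $k$. Hence the fixed locus has degree $1/k$ over $D_{v,k}$, respectively $Z_v$. This cancels the numerator of $1/(z-\psi)=k/(\nu+kz)$.

On both loci we have, in equivariant $K$-theory,
\[
TW=TZ+\sum_iN_i(-w_i\wh D)+\cO(\wh D)+\cO(F)-\cO .
\]
The degree of $\cO(\wh D)$ on the cover is $-k$ for $Y$ and $k$ for $X$. Consider a line bundle of degree $n$, with root $\delta$ at the end in $F$ and age $f'$ at the end in $Z$. At $\nu=-kz$ it contributes
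\[
\prod_{b<0}(\delta+bz)\Big/\prod_{b\le n-f'}(\delta+bz),\qquad b\equiv n-f',
\]
with factors of $T$-weight zero omitted. There is no fixed obstruction. For $\cO(F)$, the factor $b=0$, if present, cancels the Euler class coming from restriction to $F$. The other factors cancel the product in \eqref{eq:res}. The bundles $\cO(\wh D)$ and $N_i(-w_i\wh D)$ give the stated formulas.

Finally take $\alpha=1$ in \eqref{eq:Fdiv} and divide by $e^{s/z}$. The left side is $1$ at $\sQ=\theta=0$, so there $\sigma'=0$ and $K_F1=1$. The terms of order at least $-1$ in $z$ determine $K_F1+\sigma'/z$ recursively in $\sQ$ and $\theta$. The monomials $\sQ^ds^{-F\cdot d}=\sQ^{p_*d}\zeta^{\se F\cdot d}$ of curves in $F$ lie in $\mathsf M$. So the recursion stays in $\mathsf M$, and \eqref{eq:Fdiv} gives the claim for $K_F\alpha$.
\end{proof}

\subsection{The formal isomorphism}
We now specialize $S=1$ and $\sQ^d=Q^{\wh\omega\cdot d}$, so that $s=Q$ and $\zeta=1$. Up to powers of $\zeta$, only finitely many elements of $\mathsf M$ give the same monomial in $Q$ and $\theta$. As $\deg\zeta\ne0$, homogeneous series can be specialized. The Novikov variables of $Y$, $X$ and $Z$ all become $Q^{\omega\cdot d}$.

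Put $\phi_0=u_0=0$, and for $1\le j<r$ put
\[
\phi_j=\frac{(2j-1)\pi}{r-1},\qquad u_j=(r-1)\Big(\prod w_i^{w_i}\Big)^{-\frac1{r-1}}e^{\ii\phi_j}.
\]
The critical points for $Z$ are $\lambda_j=-u_j/(r-1)$. We choose $\arg(-w_i\lambda_j)=\phi_j$ and $\arg\lambda_j=r\phi_j$, so that $\log S=0$.

Write $(\sigma_j,K_j)$ for the data of Proposition~\ref{prop:cone} at $\lambda_j$. Write $(\sigma_0,K_0)$ for $(s+\sigma',K_X)$, and $\tau$ for the parameter $s+\sigma'$ of $Y$. A superscript $0$ means the value at $Q=\theta=0$. By degrees, $\tau^0$ is a sum of classes of degree $<1$, and $K_Y^0\alpha$ is polynomial in $z$. Each $\sigma_j^0-u_j$ is untwisted and nilpotent; for $j=0$ this holds because $I_X1$ is untwisted and $\deg\zeta<0$. So Lemma~\ref{lem:conv} applies to all these points.

Put $H'=\bigoplus_jH(V_j)$ and $K'=(K_j)_j$, and
\[
\Lambda_j=L_{V_j}(\sigma_j)\,e^{\sigma_j^0/z},\qquad\Lambda=\bigoplus_j\Lambda_j,\qquad\Lambda_Y=L_Y(\tau)(L_Y^0)^{-1}.
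\]
The differential equations in $Q$ and $\theta$ show that the coefficients of $\Lambda-1$ and $\Lambda_Y-1$ lie in $z^{-1}{\rm End}[z^{-1}]$. Here we use that $L_Y^0$ commutes with $\omega$, because at $Q=0$ only curves contracted by $\pi$ occur.

\begin{prop}\label{prop:formal}
After restricting $\theta$ to a suitable subspace, both $\theta\mapsto\tau$ and $\theta\mapsto\sigma=(\sigma_j)$ are formal isomorphisms over $\CC[[Q^{1/\se}]]$. There is an isomorphism $\wh\Psi:H'\to H(Y)$ over $\CC[[z,Q^{1/\se},\theta]]$ that preserves the pairing $(\ov{\,\cdot\,},\cdot)$ and satisfies
\begin{equation}\label{eq:birk}
K_Y=\wh\Psi K',\qquad\wh\Psi=\Lambda_Y\wh\Psi^0\Lambda^{-1}.
\end{equation}
The vectors $K_Y^0\alpha$ span $H(Y)[[z]]$.
\end{prop}
\begin{proof}
Use the sectors of $W$ that meet $IX$; they contain $IZ$. Pulling back a homogeneous basis of $H(X)$ gives classes $\alpha$ for which $\kappa_X\alpha$ runs over that basis. Let $\beta$ run over a homogeneous basis of $H(Z)$, and let $1\le k<r$. Pushing $\beta\wh D^{k-1}$ forward from $\wh D$ gives classes with $\kappa_X\alpha=0$ and $\alpha|_Z=\beta\lambda^k$. Call all these classes $\alpha_1,\dots,\alpha_N$. We may assume that $\theta$ was allowed to range over their span, and we now restrict it to that span.

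Consider the matrix $(K'\alpha_i)^0$ with $S$ restored. Remove the scalar factors of \eqref{eq:lead}, and divide the column of $\beta\lambda^k$ by $\lambda_1^k$. By \eqref{eq:lead} and Lemma~\ref{lem:edge}, the value at $S=0$ is block triangular, with an identity block and a Vandermonde block. By homogeneity the determinant is a power series in $z/\lambda_1$ with non-zero constant term. So the $K'\alpha_i$ form a basis.

By Proposition~\ref{prop:bilinear} and \eqref{eq:rank}, the $K_Y\alpha_i$ form a basis with the same Gram matrix. Define $\wh\Psi$ by $\wh\Psi K'\alpha_i=K_Y\alpha_i$. For any $\alpha$, the same proposition shows that $\wh\Psi K'\alpha-K_Y\alpha$ is orthogonal to this basis. Hence it vanishes.

Differentiating the transform of $M_W1$ in the direction $\alpha_i$ gives $K_Y\alpha_i=\p_i\tau\star K_Y1$ at $z=0$. So the $\p_i\tau$ are linearly independent at the origin. The same argument applies to $\sigma$.

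The module spanned by the $M_W\alpha$ is stable under $z\p_i$ and under the operator $\sQ^df\mapsto(z\,\wh\omega\cdot d+\wh\omega)\sQ^df$. The class $\wh\omega$ restricts to $\omega$ on $Z$ and to $\omega+\nu$ on $X$ and $Y$. So each transform turns these operators into $z\p_i$ and $zQ\p_Q+\omega$. It follows that $C=\Lambda_Y^{-1}\wh\Psi\Lambda$ satisfies $\p_iC=0$ and $zQ\p_QC+[\omega,C]=0$. Since $\omega$ is nilpotent, $C=\wh\Psi^0$.
\end{proof}

\section{Mellin--Barnes Integrals and Orlov's Functors}

In this section $Q=\theta=0$. Let $\cZ^0$ be the flat sections in $z$ defined with $L_Y^0$ and with $L_{V_j}^0=e^{-\sigma_j^0/z}$. The series $L_Y^0$ converges for $z\ne0$, since $z=\infty$ is a regular singular point. Define horizontal maps $\Psi_j^0(z):H(V_j)\to H(Y)$ on the universal cover of $\CC^*$ by
\[
\Psi_j^0\,\cZ^0(\xi)=\cZ^0(\Phi_j\xi).
\]

\begin{prop}\label{prop:MB}
For a suitable sign of $\sqrt{\lambda_j/c}$ in \eqref{eq:F}, the map $\Psi_j^0$ is asymptotic to $\wh\Psi^0|_{H(V_j)}$ as $z\to0$ with $|\arg z-\phi_j|<\pi/2$.
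\end{prop}
\begin{proof}
By \eqref{eq:M}, $(\ov{K_Y^0\alpha},\cZ^0(\Phi_j\xi))=\{\ov{I_Y\alpha},\Phi_j\xi\}_Y$. We shall write this as $\{J_j\alpha,\xi\}_{V_j}$, where $J_0\alpha\sim\ov{I_X\alpha}$ and, for $j\ge1$, $J_j\alpha\sim\ov{\cF(\alpha|_Z)}$ at $\lambda_j$. For $\beta\in H(V_j)$ it then follows that
\[
(\ov{K_Y^0\alpha},\Psi_j^0\beta)\sim(\ov{K_j^0\alpha},\beta)=(\ov{K_Y^0\alpha},\wh\Psi^0\beta).
\]
This suffices, since the $K_Y^0\alpha$ span.

Define a meromorphic function of $l$ with values in $H(Z)$ by
\[
\Omega(l)|_{Z_v}=\alpha_v(lz)\,\gamma(l)\prod_i\gamma(f_i+\rho_i/z-w_il).
\]
Put $\chi_0=1$, and $\chi_j(l)=e^{2\pi\ii jl}(1-e^{-2\pi\ii l})$ for $j\ge1$. In $K$-theory,
\[
TY|_D=TZ+\sum_i N_i(-w_iD)+\cO(D)-\cO .
\]
Multiply the $(v,k)$ term of $\ov{I_Y\alpha}$ by $\gamma(TY)$, and use $\gamma(x+1)=zx\gamma(x)$. The result is the push-forward of
\[
z^{-1}\gamma(TZ)\,\Big[\Omega(k+x/z)\prod_{w_ik\equiv f_i}(\rho_i-w_ix)\Big]_{x=D}.
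\]
By \eqref{eq:period}, \eqref{eq:push} and \eqref{eq:grr}, the terms with a given $k>0$ contribute
\begin{equation}\label{eq:term}
-(2\pi z)^{-m/2}\big\{\Res_{l=k}\Omega\chi_j\,dl,\ \xi|_Z\big\}_Z
\end{equation}
to $\{\ov{I_Y\alpha},\Phi_j\xi\}_Y$.

\emph{The case $j\ge1$.} The same formulas show that $\kappa_Y\alpha$ contributes \eqref{eq:term} with $k=0$. Moreover
\[
\Gamma(l)\chi_j(l)=2\pi\ii\,e^{(2j-1)\pi\ii l}/\Gamma(1-l),
\]
so $\Omega\chi_j$ has no other poles. For $|\arg z-\phi_j|<\pi/2$ it decays exponentially on vertical lines. As $r>1$, the contour can be closed to the right. We may therefore take
\[
J_j\alpha=\frac{(2\pi z)^{-m/2}}{2\pi\ii}\int_{{\rm Re}\,l=-1/2}\Omega\chi_j\,dl .
\]

Put $R=-\lambda_j/z$, so that ${\rm Re}\,R>0$, and move the contour to the vertical line through $l=-R$. Stirling's formula holds uniformly on this line. With $\lambda=lz$ and the arguments fixed above, it gives
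\[
\Omega\chi_j\sim\pm(2\pi z)^{(m+1)/2}\,\ov G\,\alpha|_Z,
\]
with a sign that does not depend on the sector. In terms of $x=-l$, the exponent is $(r-1)(x\log(x/R)-x)$. The derivative of its real part with respect to ${\rm Im}\,x$ is $-(r-1)(\arg x-\arg R)$. So the real part has its only maximum on the line at the saddle point $x=R$. Laplace's method gives the stationary phase expansion of $\pm(-2\pi z)^{-1/2}\int\ov G\,\alpha|_Z\,d\lambda$, which is $\pm\ov{\cF(\alpha|_Z)}$.

\emph{The case $j=0$.} Apply localization on $IW$ to the equivariant class
\[
z^{-1}\alpha\,\gamma(TW)\,(2\pi\ii/z)^{\deg_0}p^*\xi,
\]
expanded as a power series. The residues at $\lambda=0$ sum to zero. This says that $\{\kappa_Y\alpha,\pi^*\xi\}_Y$ is the sum of $\{\kappa_X\alpha,\xi\}_X$ and \eqref{eq:term} with $k=0$. Hence for $|\arg z|<\pi/2$ we may take
\[
J_0\alpha=\kappa_X\alpha+\sum_v\iota_{v*}\Big(\frac{\gamma(N_{Z/X})^{-1}}{2\pi\ii}\int_{{\rm Re}\,l=-1/2}\Omega\,dl\Big).
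\]
Move the contour to ${\rm Re}\,l=-n-1/2$. The residue of $\gamma(l)$ at $l=-k$ is $1/(k!(-z)^k)$, so the pole at $-k$ gives exactly the $k$-th term of $\ov{I_X\alpha}$. The remainder is $O(|z|^{(r-1)n-C})$ with $C$ independent of $n$.
\end{proof}

\begin{lem}\label{lem:lifts}
A punctured disc is covered by finitely many sectors carrying holomorphic maps $A_\nu\sim\wh\Psi^0$ with the following properties, for some $\varepsilon,\epsilon_1>0$. On overlaps, $A_\nu-A_{\nu'}=O(e^{-\epsilon_1/|z|})$. On
\[
\Sigma_j=\{|\arg z-\phi_j|<\pi/2+\varepsilon\}
\]
we have $\Psi_j^0-A_\nu|_{H(V_j)}=O(e^{-\epsilon_1/|z|})$ wherever $A_\nu$ is defined.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:MB}, $\wh\Psi^0$ is a formal isomorphism of connections in $z$. A formal power series solution of a meromorphic linear system is the asymptotic expansion of a true solution on a small sector around any given direction \cite{Wa}. This gives horizontal maps $A_\nu$.

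Any horizontal map $H(V_j)\to H(V_i)$ is $e^{(u_j-u_i)/z}$ times a finite sum of terms $z^a(\log z)^b$. If it is non-zero and asymptotic to zero on an open sector, then ${\rm Re}((u_i-u_j)/z)>0$ there. It is then exponentially small on closed subsectors. Applying this to the blocks of $A_\nu^{-1}A_{\nu'}-1$, and shrinking the sectors, gives the first estimate.

The same argument applies to $A_\nu^{-1}\Psi_j^0$ inside the half-plane $|\arg z-\phi_j|<\pi/2$. An inequality ${\rm Re}((u_i-u_j)/z)>0$ that holds just inside a boundary ray also holds on that ray, unless $u_i\in u_j+e^{\ii\phi_j}\RR_{>0}$. This does not occur for our $u_i$. So the estimate extends slightly beyond the half-plane.
\end{proof}

\section{Main Theorem}

\begin{thm}\label{thm:analytic}
Suppose that the quantum cohomologies of $X$ and $Z$ converge. Then so does that of $Y$. There are a non-empty open set $\mathcal B\subset\prod_jU_{V_j}$, an open embedding $\tau:\mathcal B\to U_Y$, and holomorphic maps $\Psi_j:H(V_j)\to H(Y)$ on $\mathcal B\times\Sigma_j$, with the following properties.
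\begin{enumerate}
\item $\Psi_j\,\cZ(\xi)(\sigma_j,z)=\cZ(\Phi_j\xi)(\tau(\sigma),z)$ for all $\xi\in H(V_j)$.
\item Each $\Psi_j$ has a limit as $z\to0$ in $\Sigma_j$, and these limits form an isometry $H'\to H(Y)$.
\item The differential of $\tau$ is an isomorphism of quantum algebras.
\item The eigenvalues of $E\star_{\sigma_j}$ lie in a prescribed neighbourhood of $u_j$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $b=(Q,\sigma)$ vary near $b^0=(0,\sigma^0)$. By Lemma~\ref{lem:conv} and the differential equations, $\Lambda(b,z)$ is holomorphic for $z\ne0$. It satisfies $\Lambda(b^0,z)=1$.

\emph{Step 1: growth of $\Lambda$.} Each $L=L_{V_j}$ satisfies
\[
z\p_zL=z^{-1}\big((E\star)L-Lc_1\big)-[\mu,L].
\]
At $b^0$ the operators $E\star-u_j$ and $c_1$ raise the degree, so they are arbitrarily small in a suitable norm. This gives (4). By Gronwall's inequality, for every $\delta>0$ we have $\Lambda^{\pm1}=O(e^{\delta/|z|})$, uniformly for $b$ close enough to $b^0$. Fix $\delta<\epsilon_1/3$.

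\emph{Step 2: a Riemann--Hilbert problem.} Put $B_\nu=A_\nu\Lambda^{-1}A_\nu^{-1}$. On overlaps,
\[
B_\nu^{-1}B_{\nu'}=1+O(e^{(2\delta-\epsilon_1)/|z|}).
\]
Take a partition of unity $\varrho_\infty+\sum\varrho_\nu=1$ on $\CC^*$. We ask that $\varrho_\infty$ vanish near $0$, and that $\varrho_\nu$ be supported in the $\nu$-th sector and depend only on $\arg z$ near $0$. Put $B=\varrho_\infty+\sum\varrho_\nu B_\nu$.

The functions $B_\nu^{-1}B-1$ and $B_\nu^{-1}\bar\p B$ are uniformly bounded and tend to $0$ as $z\to0$. They are holomorphic in $b$ and vanish at $b^0$. By the Schwarz lemma they are uniformly small for $b$ near $b^0$. So $B$ is invertible, and $\beta=B^{-1}\bar\p B$ is small and has bounded support.

Let $\mathcal C$ be the Cauchy transform, which inverts $\bar\p$. The Neumann series solves $\Xi=1+\mathcal C(\Xi\beta)$. The solution is continuous and invertible on $\PP^1$, holomorphic in $b$, and equal to $1$ at $z=\infty$ and at $b=b^0$. Hence $P=\Xi B^{-1}$ is holomorphic on $\PP^1\setminus\{0\}$, with $P(\infty)=1$ and $P=O(e^{\delta/|z|})$. The function
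\begin{equation}\label{eq:bounded}
PA_\nu\Lambda^{-1}=\Xi\,(B^{-1}B_\nu)\,A_\nu
\end{equation}
is uniformly bounded, and tends to $\Xi(b,0)\wh\Psi^0(0)$ as $z\to0$.

\emph{Step 3: identification of $P$.} Expand in powers of $b-b^0$. The coefficients of $\Lambda$ are polynomials in $z^{-1}$. By \eqref{eq:bounded} those of $P$ have moderate growth, so they are polynomials in $z^{-1}$ too. The coefficients of \eqref{eq:bounded} are bounded and asymptotic to those of $P\wh\Psi^0\Lambda^{-1}$. So the latter series has no negative powers of $z$.

By Proposition~\ref{prop:formal} we may regard $\tau$ and $\Lambda_Y$ as series in $Q^{1/\se}$ and $\sigma-\sigma^0$. By \eqref{eq:birk}, $P\Lambda_Y^{-1}$ has no negative powers of $z$. It is also $1+O(z^{-1})$. Hence $P=\Lambda_Y$.

Thus $L_Y(\tau(b))=PL_Y^0$ converges. So does $\tau(b)$, which is read off from the coefficient of $z^{-1}$ in $L_Y1$. The map $b\mapsto(Q,\tau(b))$ is locally biholomorphic by Proposition~\ref{prop:formal}. Therefore $L_Y$, and with it the quantum product, converges near $(0,\tau^0)$. Lemma~\ref{lem:conv}(b) gives $U_Y\ne\emptyset$.

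\emph{Step 4: the maps $\Psi_j$.} Put $\Psi_j=P\Psi_j^0\Lambda_j^{-1}$. By Lemma~\ref{lem:lifts} it differs from the $j$-th block of \eqref{eq:bounded} by $O(e^{(2\delta-\epsilon_1)/|z|})$ on $\Sigma_j$. So the limits exist. Their Taylor series is $\wh\Psi|_{z=0}$, which proves (2).

Now fix a small $Q\ne0$ and translate all parameters by $\omega\log Q$. This defines $\mathcal B$ and $\tau$. By \eqref{eq:div}, with $\xi'=e^{-\omega\log Q/2\pi\ii}\xi$ we have $\cZ(\xi)=\Lambda_j\cZ^0(\xi')$. Since $\Phi_j$ commutes with $\omega$, we also have $\cZ(\Phi_j\xi)=\Lambda_Y\cZ^0(\Phi_j\xi')$. This gives (1).

Finally, by (1), for $\alpha=(\alpha_j)\in H'$,
\[
z\p_\alpha\Psi_j=\Psi_j\circ(\alpha_j\star)-(d\tau(\alpha)\star)\circ\Psi_j .
\]
The left side tends to $0$ as $z\to0$, by the Cauchy estimates. So the isometry in (2) conjugates $\alpha\star$ into $d\tau(\alpha)\star$, which implies (3).
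\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:analytic}, since the domains of convergence are connected. For the rest we may assume that all three quantum cohomologies are generically semi-simple.

The eigenvalues of $E\star$ are then local coordinates at a general point. Choose $\sigma\in\mathcal B$ so that the eigenvalues of all the $E\star_{\sigma_j}$ together are distinct, and every $\phi_j$ is admissible for this set. Let $y$ belong to the asymptotic basis of $V_j$ at $(\sigma_j,\phi_j)$, with eigenvalue $u$. By Theorem~\ref{thm:analytic}, $\Psi_jy$ is a flat section for $Y$ of type $(u,\phi_j)$.

The rays $u_j+e^{\ii\phi_j}\RR_{\ge0}$ are at positive distance from one another, and
\[
2\pi>\phi_{r-1}>\dots>\phi_1>\phi_0=0 .
\]
By Theorem~\ref{thm:analytic}(4), Lemma~\ref{lem:rays} applies to the sections $\Psi_jy$, listed in the order $j=r-1,\dots,0$. They become an asymptotic basis of $Y$ after mutations. In particular they form a basis, so $\bigoplus\Phi_j:H'\to H(Y)$ is bijective.

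If $y=\cZ(\cE)$, then $\Psi_jy=\cZ(\Phi_j\cE)$. Suppose that for each $j$ the $\cE$ form a full exceptional collection. By Proposition~\ref{prop:sod} the $\Phi_j\cE$ form a full exceptional collection in $D^b(Y)$, in the same order. By \eqref{eq:chi}, mutations of the sections lift to mutations of the collection. This proves (3). The same argument with classes in $K_0$ proves the ``if'' part of (2).

Conversely, suppose that $Y$ satisfies the lattice form, and write $y=\cZ(\xi)$. The section $\Psi_jy$ belongs to an asymptotic basis at the phase $\phi_j$. So $\Phi_j\xi$ is the Chern character of a class in $K_0(Y)=\bigoplus_i\Phi_iK_0(V_i)$. Since $\bigoplus\Phi_i$ is injective on cohomology, $\xi$ is the Chern character of a class in $K_0(V_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
We use induction on $n$. Let $X'$ be the root stack along $\Delta_1,\dots,\Delta_{n-1}$. The preimage $Z'\subset X'$ of $\Delta_n$ is a smooth divisor. It is the root stack of $\Delta_n$ along the divisors $\Delta_i\cap\Delta_n$, $i<n$. By induction $X'$ and $Z'$ satisfy Gamma conjecture II. The stack in question is the weighted blowup of $X'$ along $Z'$ with weight $a_n$, so Theorem~\ref{thm:main}(3) applies. The statement on the Stokes matrix follows from \eqref{eq:chi}.
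\end{proof}

\end{document}
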